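\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\ve}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\ga}{\gamma}
\newcommand{\p}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\mD}{\mathcal D}
\newcommand{\mL}{\mathcal L}
\newcommand{\mF}{\mathcal F}
\newcommand{\mU}{\mathcal U}
\newcommand{\mB}{\mathcal B}
\newcommand{\bS}{\mathbb S}

\begin{document}

\title{\normalsize\bf STEADY PLANE NAVIER-STOKES FLOWS PAST AN OBSTACLE WITH THE NAVIER-SLIP BOUNDARY CONDITION AT LARGE REYNOLDS NUMBERS}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Leray's plane exterior problem asks for a steady viscous flow past an obstacle which attains a prescribed velocity at infinity. We study it under the Navier-slip boundary condition and obtain two results.

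First, the problem is solvable at every sufficiently large Reynolds number, provided that the friction constant $\alpha\ge0$ and the curvature $\kappa$ satisfy $\alpha+2\kappa\ge0$, or that the obstacle is symmetric about the direction of the stream. This covers all smooth convex obstacles with any friction, and all smooth simply connected obstacles with large friction. As the viscosity $\nu$ tends to zero, the solutions are uniformly $O(\nu^{1/4})$-close to potential flows, whose limiting circulation solves an explicit equation.

Second, the lift of these solutions obeys the Kutta-Joukowski law to leading order, and their drag obeys Levich's dissipation law.

\medskip
{\sc Keywords:} stationary Navier-Stokes system, plane exterior domain, Navier-slip boundary, large Reynolds number, inviscid limit.

{\sc Mathematical Subject Classification 2020:} 35Q30, 76D03, 76D05, 76D10
\end{abstract}

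\section{Introduction}

The steady motion of a viscous incompressible fluid past a plane obstacle is governed by
\begin{equation}\label{NS}
\left\{\begin{aligned}
&u\cdot\na u+\na p-\nu\Delta u=0,\quad \na\cdot u=0&&\text{in }\mD=\R^2\setminus\overline{\mathcal O},\\
&u(x)\to\boldsymbol e_1&&\text{as }|x|\to\infty.
\end{aligned}\right.
\end{equation}
Here $\mathcal O$ is a bounded simply connected domain with smooth boundary, and $1/\nu$ is the Reynolds number. On the obstacle we impose

\noindent{\bf the Navier-slip boundary condition:}
\begin{equation}\label{NSB}\tag{NSB}
u\cdot\boldsymbol n=0,\qquad 2(\bS u\cdot\boldsymbol n)_{\rm tan}+\alpha u_{\rm tan}=0\qquad\text{on }\p\mD.
\end{equation}
The vector $\boldsymbol n$ is the unit normal pointing out of $\mD$, $\bS u=\frac12(\na u+(\na u)^T)$, and the constant $\alpha\ge0$ is the reciprocal of the slip length. The curvature $\kappa$ of $\p\mathcal O$ is taken nonnegative for convex obstacles.

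For the no-slip condition, Leray \cite{Leray} constructed in 1933 solutions of the differential equations with finite Dirichlet integral. In the plane this integral does not control the value at infinity, and he left open whether \eqref{NS}$_2$ can be achieved. After the works of Gilbarg-Weinberger \cite{GW} and Amick \cite{Amick}, Korobkov-Pileckas-Russo \cite{KPR1,KPR2} showed that Leray's solutions are nontrivial and converge to some constant vector. At small Reynolds numbers, Finn-Smith \cite{FS} solved \eqref{NS}, and Korobkov-Ren \cite{KR1} proved that Leray's solutions have the right limit. For flows driven by a force in the whole plane, Guillod-Korobkov-Ren \cite{GKR} obtained the prescribed limit when it is large compared with the force. Flow past an obstacle at large Reynolds numbers has remained out of reach; see the survey \cite{KR2}.

The same difficulty is present for \eqref{NSB}. Weak solutions exist for arbitrary data (Konieczny \cite{Kon}), but to our knowledge no solution satisfying \eqref{NS}$_2$ was known at large Reynolds numbers, even for a disc with $\alpha=0$. The inviscid limit under \eqref{NSB} is well understood on finite time intervals \cite{CMR,IS}, and steady flows in a periodic channel are treated in \cite{CWW}. For steady flow past a stress-free body there is a classical formal theory, due to Levich \cite{Levich}, Moore \cite{Moore} and, in the plane, Harper \cite{Harper}. It predicts a potential flow, a weak boundary layer and wake, and a rotational inviscid region around the rear stagnation point.

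Let us describe the potential flows. After a dilation, which only rescales $\nu$, $\alpha$ and $\kappa$, there is a conformal map
\[
f:\ E=\{\zeta=re^{i\theta}:r>1\}\to\mD,\qquad f(\zeta)=\zeta+O(1)\quad\text{as }\zeta\to\infty.
\]
It is smooth up to the boundary and $f'\ne0$ in $\overline E$. With $\na^\perp=(\p_2,-\p_1)$, put
\[
\psi_\ga=(r-r^{-1})\sin\theta+\ga\log r,\qquad u^\ga=\na^\perp(\psi_\ga\circ f^{-1}).
\]
For every $\ga$, the field $u^\ga$ satisfies \eqref{NS} and $u^\ga\cdot\boldsymbol n=0$, and has clockwise circulation $2\pi\ga$. It violates the second condition in \eqref{NSB}. This leads to the following question.

\emph{Does \eqref{NS}, \eqref{NSB} have a solution when $\nu$ is small, and which circulation does the viscosity select?}

For $|\ga|<2$ write $\ga=2\sin a$ with $|a|<\pi/2$, and define
\[
b(\theta)=\frac{\alpha+2\kappa(f(e^{i\theta}))}{|f'(e^{i\theta})|},\qquad s(\theta)=\int_{-a}^{\theta}(2\sin\vartheta+\ga)\,d\vartheta,
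\]
\begin{equation}\label{Phi}
\Phi(\ga)=\int_{a-\pi}^{a+\pi}\frac{b(\theta)\,(2\sin\theta+\ga)\,|2\sin\theta+\ga|}{\sqrt{s(\theta)}}\,d\theta.
\end{equation}
Up to a factor, $\Phi(\ga)$ is the net vorticity that the two boundary layers of $u^\ga$ shed into the wake. Our first result answers the question.

\begin{theorem}\label{th1}
Let $\alpha\ge0$, and assume one of the following:
\begin{itemize}
\item[\bf I.] $\alpha+2\kappa\ge0$ on $\p\mathcal O$;
\item[\bf II.] $\mathcal O$ is symmetric about the $x_1$-axis.
\end{itemize}
Then there are $\nu_0,C>0$ and $\ga_0\in[0,2)$ such that, for every $0<\nu<\nu_0$, problem \eqref{NS}, \eqref{NSB} has a solution $(u,p)\in C^\infty(\overline\mD)$ with $\na u\in L^2(\mD)$, for which the limit \eqref{NS}$_2$ is uniform. Moreover, for some $\ga_\nu\in[-\ga_0,\ga_0]$,
\begin{equation}\label{conv}
\|u-u^{\ga_\nu}\|_{L^\infty(\mD)}\le C\nu^{1/4},\qquad
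\lim_{\nu\to0}\Big(|\Phi(\ga_\nu)|+\|\operatorname{curl}u\|_{L^2(\mD)}\Big)=0.
\end{equation}
In Case II one can take $\ga_\nu=0$.
\end{theorem}

The second result concerns the force $\boldsymbol f=(f_1,f_2)=\int_{\p\mD}(p\boldsymbol n-2\nu\bS u\cdot\boldsymbol n)\,dS$ on the obstacle.

\begin{theorem}\label{th2}
As $\nu\to0$, the solutions of Theorem \ref{th1} satisfy
\[
f_1=\nu\int_{\p\mD}(\alpha+2\kappa)|u^{\ga_\nu}|^2dS+o(\nu),\qquad f_2=2\pi\ga_\nu+O(\nu^{1/4}).
\]
In particular, for the symmetric flow past the unit disc, $f_1=4\pi(\alpha+2)\nu+o(\nu)$.
\end{theorem}

\begin{remark}
Case I needs no symmetry, and it applies to every obstacle once the slip length is small enough. The number $\nu_0$ depends on $\mathcal O$ and $\alpha$, and is obtained by compactness. We do not treat intermediate Reynolds numbers or the no-slip condition, and we make no claim of uniqueness.
\end{remark}

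Let us explain the strategy. The starting point is an idea used by Li-Pan-Yang \cite{LPY} to classify steady flows in a pipe with slip walls. The slip condition becomes a Dirichlet condition for a scalar vorticity which solves a drift-diffusion equation. One shows that this scalar vanishes, using only rough information on the drift, and is left with a harmonic flow. In our problem the Dirichlet datum is $\alpha+2\kappa$ times the slip velocity. So the vorticity does not vanish, but it is bounded independently of $\nu$, and barriers confine it to a thin layer around the dividing streamline.

Two difficulties remain. The first is at infinity, where the decay given by barriers is too slow for the Biot-Savart integral to converge. We use the circulation as an unknown to make the net vorticity flux zero. The head pressure is then single-valued, and a barrier for it gains a factor $|x|^{-1/2}$ for the vorticity.

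The second is at the rear stagnation point. At distance $\nu^{1/4}$ from it, the velocity induced by the layer is as large as $u^\ga$, and closed eddies might trap vorticity. We modify the equation there so that its blow-up limits nearly solve $\Delta\Psi=\mu F(\Psi)$ in a half-plane. The sliding method of Berestycki-Nirenberg \cite{BN} shows that solutions of this equation have no eddies. It follows that the modification is inactive, and a degree argument finishes the proof. Theorem \ref{th2} comes from the energy identity for $\bS u$, which is also the basis of the first theorem in \cite{LPY}.

Below, $c$ and $C$ are positive constants that may depend on $\mathcal O$ and $\alpha$, but not on $\nu$, $\ga$, or the parameters $R$, $\sigma$, $\delta$ introduced later. Further dependence is shown by subscripts. We write $A\simeq B$ for $cB\le A\le CB$, and we set
\[
\ve=\nu^{1/4},
\]
which is always assumed small. Section 2 proves Theorem \ref{th1}, Section 3 proves Theorem \ref{th2}, and the Appendix rewrites \eqref{NSB} in terms of the vorticity.

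\section{Proof of Theorem \ref{th1}}

Section \ref{S1} transfers the problem to $E$, and Section \ref{S2} studies the half-plane equation. The modified problem is set up in Section \ref{S3}. Its solutions are estimated near the obstacle in Section \ref{S4} and in the wake in Section \ref{S5}. We conclude in Section \ref{S6}.

\subsection{Preliminaries}\label{S1}

\subsubsection{Reformulation outside the unit disc}

In this section $x$ denotes a point of $E$, identified with $\zeta=x_1+ix_2$. Let $J=|f'|^2\simeq1$. Given a stream function $\psi$, put
\[
U=\na^\perp\psi,\qquad\Psi=\psi/\ve^2,\qquad\mL=\nu\Delta-U\cdot\na.
\]
If $\mL\om=0$, the flux
\[
\mF=\int_{r=\rho}(\om\,U\cdot\boldsymbol e_r-\nu\p_r\om)\,dS
\]
does not depend on $\rho>1$. We shall solve
\begin{equation}\label{sys}
\left\{\begin{aligned}
&\Delta\psi=J\om,\quad\mL\om=0&&\text{in }E,\\
&\psi=0,\quad\om=b\,\p_r\psi&&\text{on }\p E,\\
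&\mF=0,\quad U\to\boldsymbol e_1&&\text{as }r\to\infty.
\end{aligned}\right.
\end{equation}
The conditions $\mL\om=0$ and $\mF=0$ say exactly that there is a single-valued function $Q$ with
\begin{equation}\label{Q}
\na Q=\om\na\psi+\nu\na^\perp\om.
\end{equation}
This relation is conformally invariant. In $\mD$ it is the momentum equation for $u=\na^\perp(\psi\circ f^{-1})$ and $p=Q\circ f^{-1}-|u|^2/2$. By the Appendix, a smooth solution of \eqref{sys} therefore solves \eqref{NS}, \eqref{NSB}.

We call $h$ a supersolution if $\mL h\le0$ almost everywhere. The maximum principle is used for functions in $W^{2,2}_{\rm loc}$ \cite[Theorem 9.1]{GT}.

\subsubsection{The potential flow and its boundary layer}

The field $V=\na^\perp\psi_\ga$ has complex velocity
\[
w=V_1-iV_2=1+\frac{i\ga}{\zeta}-\frac1{\zeta^2}=\frac{(\zeta-\zeta_-)(\zeta-\zeta_+)}{\zeta^2},\qquad\zeta_-=-e^{ia},\quad\zeta_+=e^{-ia}.
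\]
The fluid moves from the front point $\zeta_-$ to the rear point $\zeta_+$ along two arcs, on which $\pm(2\sin\theta+\ga)>0$. Along them $s$ decreases from $T_\pm=s(a\pm\pi)$ to $0$.

In Case I we have $b\ge0$, and $b\not\equiv0$ because $\int\kappa\,dS=2\pi$. As $\ga\to2$ we have $T_-\to0$, and the lower arc contributes $O(\sqrt{T_-})$ to \eqref{Phi}. The upper arc contributes at least $T_+^{-1/2}\int_{-a}^{a+\pi}b(2\sin\theta+\ga)^2d\theta$, which has a positive limit. The case $\ga\to-2$ is analogous. So we can fix $\ga_0\in(0,2)$ with
\begin{equation}\label{sign}
\Phi(-\ga_0)<0<\Phi(\ga_0).
\end{equation}
In Case II we put $\ga_0=0$. From now on $|\ga|\le\ga_0$.

The velocity potential is multi-valued, so we need another function that increases along the flow. The function $q=(2\zeta-i\ga)/(2\zeta+i\ga)$ satisfies $\operatorname{Re}q\simeq|q|\simeq1$ in $\overline E$, and $wq=1+O(\zeta^{-2})$. Thus $wq$ has a primitive $\zeta+O(\zeta^{-1})$ in $E$. Let $\tau$ be its real part. With $d=\min\{1,|\zeta-\zeta_-|,|\zeta-\zeta_+|\}$, we have
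\begin{equation}\label{tau}
\Delta\tau=0,\quad\tau=x_1+O(1),\quad|\na\tau|\simeq|V|\simeq d,\quad V\cdot\na\tau=|w|^2\operatorname{Re}q\simeq d^2.
\end{equation}
In particular $\tau-\tau(\zeta_-)\ge c|\zeta-\zeta_-|^2$ on $\p E$.

On the two arcs, write $b(2\sin\theta+\ga)=g_\pm(s)$. Then $|g_\pm(s)|\le C\min\{s,T_\pm-s\}^{1/2}$. For $\pm z>0$ define
\[
\Omega_\pm(s,z)=\int_s^{T_\pm}\frac{g_\pm(s')\,|z|}{2\sqrt\pi\,(s'-s)^{3/2}}\exp\Big(-\frac{z^2}{4(s'-s)}\Big)ds',\qquad F(z)=\Omega_\pm(0,z),
\]
and set $F(0)=0$. The function $\Omega_\pm$ solves $\p_s\Omega_\pm+\p_z^2\Omega_\pm=0$ with $\Omega_\pm(s,0)=g_\pm(s)$. It is uniformly continuous, and smooth up to $z=0$ for $0<s<T_\pm$. It is bounded by $\sup_{s'\ge s}|g_\pm(s')|$ and by $Ce^{-|z|}$.

The profile $F$ depends continuously on $\ga$ in the uniform norm, and is smooth away from $0$. Differentiation gives $|F'(z)|\le C\int_0^{T_\pm}s^{-1}e^{-z^2/(8s)}ds$. Hence, with $M_0=5\max|b|$,
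\begin{equation}\label{F}
|F|\le\min\{M_0,Ce^{-|z|}\},\qquad|F'(z)|\le C\Big(1+\log_+\frac1{|z|}\Big),\qquad\int_\R F\,dz=\frac{\Phi(\ga)}{\sqrt\pi}.
\end{equation}
The last identity holds because the $z$-integral of the kernel at $s=0$ is $(\pi s')^{-1/2}$.

\subsubsection{Velocity induced by a thin layer}

\begin{lemma}\label{thin}
Let $S$ be the intersection of $E$, or of a half-plane, with a square of side $\ell$ parallel to the axes. If $Z\in C^1(S)$ and $|\p_iZ|\ge1/h$ in $S$ for one index $i$, then
\[
\sup_{x\in\R^2}\int_S\frac{dx'}{(1+Z(x')^2)\,|x-x'|}\le C\ell^{1/4}h^{3/4}.
\]
\end{lemma}

\begin{proof}
A line in the $i$-th direction meets $S$ in at most two intervals. On them $(1+Z^2)^{-1}$ is at most $1$ and has integral at most $Ch$. So its integral against $|x_i-x_i'|^{-1/4}$ is at most $Ch^{3/4}$. Now use $|x-x'|^{-1}\le|x_i-x_i'|^{-1/4}|x_j-x_j'|^{-3/4}$, $j\ne i$, and integrate in $x_j'$.
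\end{proof}

\subsection{Monotonicity of the limit flow in a half-plane}\label{S2}

Let $\mathbb H=\{y\in\R^2:y_2>0\}$, $k=\sqrt{4-\ga^2}$ and $0\le\mu\le\sup J$. For $e\in L^\infty(\mathbb H)$ and $K>0$, consider solutions $\Psi\in W^{2,3}_{\rm loc}(\overline{\mathbb H})$ of
\begin{equation}\label{half}
\Delta\Psi=\mu\big(F(\Psi)+e\big)\ \text{ in }\mathbb H,\qquad\Psi=0\ \text{ on }\p\mathbb H,\qquad|\na(\Psi-ky_1y_2)|\le K.
\end{equation}
The gradient of the Dirichlet Green function of $\mathbb H$ is bounded by $(\pi|y-y'|)^{-1}$.

\begin{lemma}\label{mono}
Let $\Psi$ solve \eqref{half} with $e=0$. Then:
\begin{itemize}
\item[(i)] $\p_1\Psi>0$ in $\mathbb H$ and $\p_1\p_2\Psi>0$ on $\p\mathbb H$;
\item[(ii)] $I:=\sup_y\int_{\mathbb H}|\mu F(\Psi(y'))|\,|y-y'|^{-1}dy'\le K_0$, where $K_0$ does not depend on $K$, $\ga$, $\mu$ or $\Psi$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) In this part constants may depend on $K$. By elliptic regularity, $\Psi\in C^{2,1/2}_{\rm loc}(\overline{\mathbb H})$, and $\na(\Psi-ky_1y_2)$ is uniformly H\"older continuous with exponent $1/2$. Let $Y=(K+1)/k$, so that $\p_1\Psi\ge1$ for $y_2\ge Y$. For $h>0$, the function
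\[
D_h(y)=\Psi(y_1+h,y_2)-\Psi(y_1,y_2)
\]
is bounded in the strip $0\le y_2\le Y$. It vanishes at $y_2=0$ and is at least $h$ at $y_2=Y$. By \eqref{F},
\[
|\Delta D_h|\le\beta(|D_h|),\qquad\beta(t)=Ct\big(1+\log_+(1/t)\big),
\]
and $\beta$ is nondecreasing. We claim that, for some $h_0>0$,
\begin{equation}\label{slide}
D_h\ge0\text{ in the strip}\quad\Longrightarrow\quad D_h\ge\min\{h,h_0\}^2\,y_2\text{ in the strip}.
\end{equation}
Put $h'=\min\{h,h_0\}$ and $\varphi(t)=h'^2(t+t^{3/2})e^{\lambda t}$, where $\lambda^2=C'\log(1/h')$. On $(0,Y]$,
\[
\varphi''\ge(\lambda^2+ct^{-3/2})\varphi,\qquad\log_+(1/\varphi)\le2\log(1/h')+\log_+(1/t).
\]
Taking $C'$ large and then $h_0$ small, we get $\varphi''\ge\beta(\varphi)$ and $\varphi(Y)\le h'$. Then $(\varphi(y_2)-D_h)_+$ is a bounded subharmonic function in the strip with zero boundary values. It vanishes, which proves \eqref{slide}.

The set of $h>0$ with $D_h\ge0$ in the strip is closed in $(0,\infty)$. It is nonempty because $D_h\ge(kh-2K)y_2$. It is open by \eqref{slide}, since $|D_h-D_{\tilde h}|\le Cy_2|h-\tilde h|^{1/2}$ for $|h-\tilde h|\le1$. Hence it equals $(0,\infty)$, and $\p_1\Psi\ge0$.

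For each $y_2\in(0,Y]$, the function $\Psi(\cdot,y_2)$ has a unique zero $z(y_2)$. By \eqref{slide}, $|\Psi|\ge y_2\min\{|y_1-z(y_2)|,h_0\}^2$. Together with \eqref{F} and the bound $\p_1\Psi\ge1$ for $y_2\ge Y$, this shows that $P:=\mu F'(\Psi)\in L^3_{\rm loc}(\overline{\mathbb H})$. Since $F$ is absolutely continuous and $\Psi$ is monotone in $y_1$, we may differentiate the equation to get $\Delta\p_1\Psi=P\,\p_1\Psi$.

Extend $P$ by zero. On every small disc, the equation $\Delta\varphi=P\varphi$ has a positive solution in $W^{2,3}\subset C^1$. The quotient $\p_1\Psi/\varphi$ solves an equation with bounded drift and no zero order term. So the strong maximum principle and Hopf's lemma apply, and (i) follows.

(ii) For $\rho\ge CK$, the set $\{\rho\le|y|\le2\rho\}$ is covered by a bounded number of squares of side $\simeq\rho$, on each of which some partial derivative of $\Psi$ has modulus at least $c\rho$. By Lemma \ref{thin} and \eqref{F}, this set contributes at most $C\rho^{-1/2}$ to $I$. Thus $I<\infty$.

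The difference between $\Psi-ky_1y_2$ and the Green potential of $\mu F(\Psi)$ is harmonic, has bounded gradient and vanishes on $\p\mathbb H$. It is therefore a multiple of $y_2$, which we remove by a translation in $y_1$. After this, $|\na(\Psi-ky_1y_2)|\le I$.

Suppose that $I_j\to\infty$ for a sequence of solutions normalized in this way. The functions $\tilde\Psi_j(y)=I_j^{-2}\Psi_j(I_jy)$ satisfy
\[
|\na(\tilde\Psi_j-k_jy_1y_2)|\le1,\qquad|\Delta\tilde\Psi_j|\le Ce^{-I_j^2|\tilde\Psi_j|},\qquad\sup_y\int_{\mathbb H}\frac{|\Delta\tilde\Psi_j(y')|}{|y-y'|}\,dy'=1.
\]
By Lemma \ref{thin}, the exterior of a fixed large disc contributes $O(I_j^{-3/2})$ to the last integral. A subsequence converges weakly in $W^{2,3}_{\rm loc}$ and locally uniformly to some $\tilde\Psi\not\equiv0$. The limit is harmonic on $\{\tilde\Psi\ne0\}$. Its second derivatives vanish almost everywhere on $\{\tilde\Psi=0\}$, as for any Sobolev function. So $\tilde\Psi$ is harmonic and its zero set is null. Then $\Delta\tilde\Psi_j\to0$ almost everywhere, hence in $L^3_{\rm loc}(\overline{\mathbb H})$, and the contribution of the disc tends to zero too. This is a contradiction.
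\end{proof}

From now on we fix
\[
K=K_0+1.
\]
We write $\mB(X)=[-X,X]\times[0,X]$.

\begin{lemma}\label{pert}
For every $X\ge1$ there are $\delta_0,c_1>0$ such that each solution of \eqref{half} with $\|e\|_{L^\infty}\le\delta_0$ satisfies
\[
\p_1\Psi\ge c_1y_2-C_X\|e\|_{L^3(\mB(2X))}\qquad\text{in }\mB(X).
\]
\end{lemma}

\begin{proof}
Write $\Psi=\Psi'+\Psi''$, where $\Psi''$ is the Green potential of $\mu e\mathbf 1_{\mB(2X)}$. Then $|\na\Psi''|\le C_X\|e\|_{L^3(\mB(2X))}$. Since $\Delta\Psi'=\mu F(\Psi)$ in $\mB(2X)$, Schauder estimates bound $\Psi'$ in $C^{2,1/2}(\mB(X))$.

It suffices to prove $\p_1\Psi'/y_2\ge c_1$ in $\mB(X)$. Otherwise there is a sequence with $\|e_j\|_{L^\infty}\to0$ and $\limsup_j\inf_{\mB(X)}\p_1\Psi_j'/y_2\le0$. Along a subsequence the parameters converge, and $\Psi_j$ converges locally to a solution $\Psi$ with $e=0$. Also $\Psi_j'\to\Psi$ in $C^2(\mB(X))$, so $\p_1\Psi_j'/y_2\to\p_1\Psi/y_2$ uniformly there. By Lemma \ref{mono}(i), this limit has a positive lower bound, a contradiction.
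\end{proof}

\subsection{A modified problem}\label{S3}

\subsubsection{Uniform bounds of the vorticity}

Let $R\ge2$ and $A_R=\{1\le r\le R\}$. Extend $W\in C(A_R)$ by zero, and define
\begin{equation}\label{v}
\psi=\psi_\ga+v,\qquad v(x)=\frac1{2\pi}\int_E\log\frac{|x|\,|x-x'|}{|x'|\,|x-x'^*|}\,W(x')\,dx',\qquad x'^*=\frac{x'}{|x'|^2}.
\end{equation}
Then $\Delta\psi=W$ in $E$ and $\psi=0$ on $\p E$. We have
\[
\Big|\na_x\log\frac{|x|}{|x-x'^*|}\Big|=\frac1{|x|\,|x'|\,|x-x'^*|}\le\frac1{|x-x'|},
\]
and therefore
\begin{equation}\label{BS}
|\na v(x)|\le\frac1\pi\int_E\frac{|W(x')|}{|x-x'|}\,dx'.
\end{equation}
Let $\mU\subset C(A_R)$ be the bounded open convex set given by
\begin{equation}\label{set}
\|W\|_{L^\infty}<M_0\sup J+1,\qquad\|r^{3/4}W\|_{L^\infty}<\ve^{-1},\qquad\|\na v\|_{L^\infty(E)}<K\ve.
\end{equation}
Let $W\in\overline\mU$. By \eqref{tau} there is a constant $L_0$ such that, with $B_\pm=\{x\in\overline E:|\zeta-\zeta_\pm|\le L_0\ve\}$,
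\begin{equation}\label{good}
|U|\simeq d\ge\ve,\quad U\cdot\na\tau\simeq d^2\quad\text{outside }B_-\cup B_+;\qquad|U|\le C\ve,\quad|\Psi|\le C\quad\text{in }B_\pm.
\end{equation}
For $x_1>0$ and $m\in\{2,8\}$, put
\[
H_m=x_1^{-3/10}\,\Theta_m\Big(\frac{\Psi}{\sqrt{x_1}}\Big),\qquad\Theta_m(\xi)=\Big(1+\frac{\xi^2}{4m+4}\Big)^{-m}.
\]

\begin{lemma}\label{lin}
There are constants $A\ge1$ and $X_1\ge4$ such that, for $W\in\overline\mU$,
\begin{equation}\label{Hm}
\mL H_m\le-\frac{H_m}{100\,x_1}\quad\text{for }x_1\ge X_1,\qquad|U-\boldsymbol e_1|\le\frac12\quad\text{for }r\ge\frac{X_1}2.
\end{equation}
The problem
\[
\mL\om=0\ \text{ in }E,\qquad\om=b\,\p_r\psi\ \text{ on }\p E,\qquad\om\to0\ \text{ at infinity}
\]
has a unique solution $\om\in C(\overline E)\cap W^{2,3}_{\rm loc}(E)$, and
\begin{equation}\label{env}
|\om|\le\min\{M_0,\,Ce^{Ax_1-|\Psi|}\}\ \text{ in }E,\qquad|\om|\le CH_8\ \text{ for }x_1\ge X_1.
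\end{equation}
For fixed $\nu$ and $R$, the map $(W,\ga)\mapsto(\om,\mF)\in C(A_R)\times\R$ is continuous and compact.
\end{lemma}

\begin{proof}
With $t=\xi^2/(4m+4+\xi^2)\in[0,1)$, a direct computation gives
\[
\frac{\Theta_m''+\frac12\xi\Theta_m'}{\Theta_m}=-\frac{m(1-t)}{2m+2}-mt^2\le-\frac{1-t}3-2t^2\le-\frac{23}{72}.
\]
Writing $H_m=h(x_1,\Psi)$, we deduce $h_{\Psi\Psi}-h_1\le-\frac7{360}h/x_1$. Since $U\cdot\na\Psi=0$,
\[
\mL H_m=|U|^2h_{\Psi\Psi}-U_1h_1+\ve^2Wh_\Psi+2\ve^2\p_1\psi\,h_{1\Psi}+\nu h_{11}.
\]
We have $|\p_1^i\p_\Psi^jh|\le Cx_1^{-i-j/2}h$ for $i+j\le2$. By \eqref{set}, the last three terms are $O(\ve h/x_1)$, and $|U-\boldsymbol e_1|\le C/r+K\ve$. This proves \eqref{Hm} for large $X_1$.

Next let $h_\pm=e^{A\tau\pm\Psi}$. Outside $B_-\cup B_+$, \eqref{good} gives
\[
\frac{\mL h_\pm}{h_\pm}\le2|U|^2+2\nu A^2|\na\tau|^2+\ve^2|W|-A\,U\cdot\na\tau\le0
\]
if $A$ is large and $\ve$ is small. On $\p E\cup B_-\cup B_+$ we have $h_\pm\ge c$.

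Solve the Dirichlet problem on $\{1<r<\rho\}$ with zero data on $r=\rho$. The maximum principle gives the three bounds in \eqref{env}, one after another, uniformly in $\rho$. Since
\begin{equation}\label{psilow}
|\psi|\ge|x_2|-K\ve r-C(1+\log r),
\end{equation}
these bounds force uniform decay at infinity, and exponential decay in each half-plane $\{x_1\le X\}$. Letting $\rho\to\infty$ gives a solution. It is unique by the maximum principle.

For fixed $\nu$ and $R$, the boundary data are bounded in $C^{1/2}(\p E)$. Boundary H\"older estimates and interior $W^{2,3}$ estimates \cite[Theorems 8.29 and 9.11]{GT} give compactness. Continuity follows from compactness, uniform decay and uniqueness.
\end{proof}

\subsubsection{Modification near the rear stagnation point}

Near $\zeta_+$ we use the conformal coordinates $y$ defined by
\[
\theta=-a+\ve y_1,\qquad r=e^{\ve y_2}.
\]
In these coordinates
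\begin{equation}\label{resc}
\Delta_y\Psi=r^2W,\qquad\mL_y\om:=\ve^2\Delta_y\om+\p_{y_2}\Psi\,\p_{y_1}\om-\p_{y_1}\Psi\,\p_{y_2}\om=0.
\end{equation}
Fix a small $\rho_0>0$. For $|y_1|\le\rho_0/\ve$ and $0\le y_2\le2\ve^{-1/2}$, \eqref{set} gives
\[
\p_{y_1}\Psi=\tfrac2\ve\sinh(\ve y_2)\cos(\ve y_1-a)+O(1),\qquad
\p_{y_2}\Psi=\tfrac2\ve\big(\sin(\ve y_1-a)+\sin a\big)+O(1).
\]
So we can fix $X\ge2$ such that, in this region,
\begin{equation}\label{cone}
\begin{gathered}
|\na_y\Psi|\le C(1+|y|),\qquad\p_{y_1}\Psi\ge cy_2\quad\text{if }y_2\ge X,\\
\operatorname{sgn}(y_1)\,\p_{y_2}\Psi\ge c|y_1|\quad\text{if }|y_1|\ge X-1.
\end{gathered}
\end{equation}
Take $\delta_0,c_1$ from Lemma \ref{pert} for this $X$, with $c_1$ smaller than the constant $c$ in \eqref{cone}. A number $\delta\in(0,\delta_0]$ will be fixed in Lemma \ref{rear}. Let $[t]_\delta=\max\{-\delta,\min\{t,\delta\}\}$. Let $\chi_\ve(y)\in[0,1]$ be continuous, even in $y_1$, equal to $1$ on $\mB(\frac12\ve^{-1/2})$ and supported in $\mB(\ve^{-1/2})$. Define
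\[
\tilde\om=(1-\chi_\ve)\,\om+\chi_\ve\big(F(\Psi)+[\om-F(\Psi)]_\delta\big).
\]
We call $(\sigma,W,\ga)\in[0,1]\times\overline\mU\times[-\ga_0,\ga_0]$ \emph{admissible} if
\begin{equation}\label{fix}
W=\sigma J\tilde\om\qquad\text{in }A_R.
\end{equation}
Since $\tilde\om$ lies between $\om$ and $F(\Psi)$, an admissible $W$ satisfies the first inequality of \eqref{set} strictly. Also $|W|\le Ce^{-|\Psi|}$ for $r\le X_1$.

\subsection{Convergence of the vorticity near the obstacle}\label{S4}

All limits in this subsection are taken along an arbitrary sequence of admissible triples with $\ve\to0$ and arbitrary $R$. The conclusions are therefore uniform in $R$ and in the triple. The condition $\mF=0$ is not assumed here.

\subsubsection{The front stagnation point and the boundary layers}

Near each open arc, extend $s$ by $\na s=-V$. This extension is harmonic.

\begin{lemma}\label{layer}
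(i) For small $\rho>0$, $\limsup_{\ve\to0}\sup_{|\zeta-\zeta_-|\le\rho}|\om|\le C\rho$.

(ii) For small $\rho>0$ and any $\Lambda>0$, let $S_\pm(\rho,\Lambda)$ be the layer $\{\rho\le s\le T_\pm-\rho,\ |\Psi|\le\Lambda\}$ adjacent to the corresponding arc. Then $\om-\Omega_\pm(s,\Psi)\to0$ uniformly on $S_\pm(\rho,\Lambda)$.
\end{lemma}

\begin{proof}
(i) The function $\tilde\tau=\tau-\tau(\zeta_-)-\ve\log r$ is harmonic, and
\[
|\na\tilde\tau|=|q/\zeta|\,|\zeta w-\ve/q|.
\]
Near $\zeta_-$ we have $\operatorname{Re}(\zeta w)=(r-r^{-1})\cos\theta\le0$ and $\operatorname{Re}(1/q)\ge c$. Hence $|\na\tilde\tau|\ge c\ve$ in $B_-$. It follows that $U\cdot\na\tilde\tau\ge-C_1|\na\tilde\tau|^2$ and $|\tilde\tau|\le C_1\ve^2$ in $B_-$. Outside $B_-\cup B_+$ we have $U\cdot\na\tilde\tau\ge c_2|\na\tilde\tau|^2$, provided $L_0$ was chosen large. Let $m(t)=-C_1$ for $|t|\le C_1\ve^2$ and $m(t)=c_2$ otherwise, and put
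\[
H(t)=\int_{-\infty}^t\exp\Big(\frac1\nu\int_0^{t'}m\Big)dt'.
\]
The set $\{\tilde\tau\le2\rho^2\}$ does not meet $B_+$. In it,
\[
\mL H(\tilde\tau)=H'(\tilde\tau)\big(m(\tilde\tau)|\na\tilde\tau|^2-U\cdot\na\tilde\tau\big)\le0.
\]
On its intersection with $\p E$ we have $|\om|\le C(\rho+\ve)$. The maximum principle yields
\[
|\om|\le C(\rho+\ve)+M_0H(\tilde\tau)/H(2\rho^2)\qquad\text{in }\{\tilde\tau\le2\rho^2\}.
\]
Now $H(\rho^2)/H(2\rho^2)\le C\nu^{-1}e^{(C\ve^2-c_2\rho^2)/\nu}\to0$, and $\tilde\tau\le\rho^2$ when $|\zeta-\zeta_-|\le c\rho$. This proves (i).

(ii) Consider the upper arc; the lower one is the same. The layer $S=S_+(\rho,\Lambda)$ has thickness $O(\ve^2)$, because $\p_r\psi\ge c_\rho$ near this part of the arc. In $S$ we have $U\cdot\na s=-|V|^2+O(\ve)\le-c_\rho$. Therefore
\[
\mL\,\Omega_+(s,\Psi)=|V|^2(\p_z^2\Omega_++\p_s\Omega_+)+O(\ve)=O(\ve),
\]
with constants depending on $\rho$ and $\Lambda$. Also $\mL(T_+-s)\le-c_\rho$ and $\mL e^{(\rho-s)/\ve}\le0$.

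The difference $|\om-\Omega_+(s,\Psi)|$ is $O(\ve)$ on the wall, and at most $Ce^{-\Lambda}$ where $\Psi=\Lambda$. It is at most $2M_0$ where $s=\rho$. By (i) it is at most $C\sqrt\rho+o(1)$ where $s=T_+-\rho$. The maximum principle gives
\[
|\om-\Omega_+(s,\Psi)|\le C\sqrt\rho+Ce^{-\Lambda}+o(1)+\sqrt\ve\,(T_+-s)+2M_0e^{(\rho-s)/\ve}\quad\text{in }S.
\]
Restrict this inequality to a fixed smaller layer. Let $\ve\to0$, and then $\rho\to0$ and $\Lambda\to\infty$.
\end{proof}

\subsubsection{The rear stagnation point}

\begin{lemma}\label{rear}
If $\delta$ is fixed small enough, then
\begin{equation}\label{rearconv}
\sup_{y\in\mB(\ve^{-1/2})}|\om-F(\Psi)|\to0.
\end{equation}
In particular $\tilde\om=\om$ for small $\ve$. Along a subsequence, $\Psi$ converges in $C^1_{\rm loc}(\overline{\mathbb H})$ to a solution $\Psi_*$ of \eqref{half} with $e=0$, and $W\to\mu F(\Psi_*)$ locally uniformly in $y$.
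\end{lemma}

\begin{proof}
All derivatives in this proof are taken in $y$.

{\bf Step 1. The incoming layers.} We show that
\begin{equation}\label{sides}
\sup\big\{|\om-F(\Psi)|:\ X\le|y_1|\le\ve^{-1/2},\ 0\le y_2\le2\ve^{-1/2}\big\}\to0.
\end{equation}
We treat $y_1>0$. Fix $\Lambda$ large, $\eta\in(0,M_0)$ and $\rho<\rho_0$. Take $\tilde F$ with $|\tilde F-F|\le\eta$ and $\|\tilde F\|_{C^2}\le C_\eta$. Consider the layer
\[
\{X-1\le y_1\le\rho/\ve,\ 0\le\Psi\le\Lambda\}.
\]
By \eqref{cone}, $y_2\le C\Lambda$ in this layer, and
\[
|\mL_y\tilde F(\Psi)|\le C_{\eta,\Lambda}\ve^2y_1^2,\qquad\mL_y(\rho^2-\ve^2y_1^2)\le-c\ve^2y_1^2,\qquad\mL_ye^{-y_1/\ve}\le0.
\]
The difference $|\om-F(\Psi)|$ is at most $C\rho$ on the wall and at most $Ce^{-\Lambda}$ where $\Psi=\Lambda$. Where $y_1=\rho/\ve$, Lemma \ref{layer}(ii) and the uniform continuity of $\Omega_+$ bound it by $\varpi(\rho)+o(1)$, with $\varpi(\rho)\to0$ as $\rho\to0$. The maximum principle gives
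\[
|\om-F(\Psi)|\le2\eta+Ce^{-\Lambda}+C\rho+\varpi(\rho)+C_{\eta,\Lambda}\rho^2+o(1)+3M_0e^{-(y_1-X+1)/\ve}.
\]
Where $\Psi\ge\Lambda$, the left side is at most $Ce^{-\Lambda}$. Let $\ve\to0$, then $\rho\to0$, and finally $\eta\to0$ and $\Lambda\to\infty$. This proves \eqref{sides}.

{\bf Step 2. The blow-up limit.} Pass to a subsequence along which $\ga$ and $\sigma$ converge, $\Psi\to\Psi_*$ in $C^1_{\rm loc}(\overline{\mathbb H})$, and $\chi_\ve[\om-F(\Psi)]_\delta\to e$ weakly-$*$ in $L^\infty$. By \eqref{set}, \eqref{resc} and \eqref{fix}, $\Psi_*$ solves \eqref{half} with $\mu=\lim\sigma J(\zeta_+)$ and $|e|\le\delta$. By Step 1, $e=0$ for $|y_1|\ge X$. Let $\eta_*\ge0$ be the smallest number such that
\begin{equation}\label{eta}
\p_1\Psi_*\ge c_1y_2-\eta_*\qquad\text{for }|y_1|\le X,\ y_2\ge0.
\end{equation}
Lemma \ref{pert} and \eqref{cone} give
\begin{equation}\label{eta2}
\eta_*\le C\|e\|_{L^3(\mB(2X))}\le C\delta.
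\end{equation}
We require $C\delta<c_1/4$.

{\bf Step 3. A barrier through the stagnation region.} Fix $\eta\in(\eta_*,c_1/4)$ and put $h=2\eta/c_1$. By \eqref{eta} and \eqref{cone}, for small $\ve$,
\[
\p_1\Psi\ge c_1(y_2-h)\qquad\text{in }\Sigma=[-X,X]\times[0,2\ve^{-1/2}].
\]
Let $G(t)=\exp\big(c_1t(t-2h)/(2\ve^2)\big)$, so that $\ve^2G'=c_1(t-h)G$. Define
\[
P_1(y_2)=\ve\int_0^{y_2}\min\{1,G\}\,dt,\qquad P_2(y_2)=\int_0^{y_2}G\,dt\Big/\int_0^{2\ve^{-1/2}}G\,dt.
\]
Then $\mL_yP_1\le0$ and $\mL_yP_2\le0$ in $\Sigma$. For $y_2>2h$ we have more precisely $\mL_yP_1\le-\frac12c_1\ve y_2$. Both functions tend to zero uniformly for $y_2\le\ve^{-1/2}$.

On $\Sigma\cap\{y_2\le2h\}$ we have $|\Psi|\le C_2\eta$. Put $\lambda=C_2\eta$. Let $\varphi(z)\in[0,1]$ be smooth, equal to $1$ for $|z|\le\lambda$ and to $0$ for $|z|\ge2\lambda$. Set
\[
F^+=\varphi\max_{|z|\le2\lambda}F+(1-\varphi)F.
\]
This function is smooth and constant on $[-\lambda,\lambda]$. By \eqref{F}, $0\le F^+-F\le C\eta^{9/10}\varphi$. For small $\ve$,
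\[
|\mL_yF^+(\Psi)|\le C_\eta\ve^2(1+y_2^2)\mathbf 1_{\{y_2>2h\}}\le-\mL_yP_1\qquad\text{in }\Sigma.
\]
On the wall, $\om=O(\ve)$ and $F^+(0)\ge0$. On the sides of $\Sigma$ we use \eqref{sides}, and on the top $P_2=1$. The maximum principle gives $\om\le F^+(\Psi)+P_1+2M_0P_2+o(1)$ in $\Sigma$. The same argument applies to $-\om$ and $-F$. Hence
\begin{equation}\label{core}
|\om-F(\Psi)|\le C\eta^{9/10}\varphi(\Psi)+o(1)\qquad\text{for }|y_1|\le X,\ y_2\le\ve^{-1/2}.
\end{equation}

{\bf Step 4. Vanishing of $\eta_*$.} By \eqref{core} and Step 1, $|e|\le C\eta^{9/10}$, and $e$ vanishes outside $\{|y_1|\le X,\ |\Psi_*|\le2\lambda\}$. By \eqref{eta}, $\p_1\Psi_*\ge\sqrt\eta$ for $|y_1|\le X$ and $y_2\ge C\sqrt\eta$. So this set meets $\mB(2X)$ in measure at most $C\sqrt\eta$. Then \eqref{eta2} gives
\[
\eta_*\le C\eta^{\frac9{10}+\frac16}=C\eta^{16/15}.
\]
Letting $\eta\downarrow\eta_*$, we obtain $\eta_*\le C\delta^{1/15}\eta_*$, where $C$ does not depend on $\delta$ or on the sequence. We fix $\delta$ so small that this forces $\eta_*=0$. Now $\eta$ can be arbitrarily small in \eqref{core}. With \eqref{sides}, this proves \eqref{rearconv} along the subsequence, and so $e=0$. The original sequence was arbitrary, and the lemma follows.
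\end{proof}

\subsubsection{The vorticity flux}

\begin{lemma}\label{flux}
$\ve^{-2}\mF=\Phi(\ga)/\sqrt\pi+o(1)$.
\end{lemma}

\begin{proof}
Let $\chi$ be a radial nonincreasing cut-off which equals $1$ for $\log r\le\frac12\sqrt\ve$ and $0$ for $\log r\ge\sqrt\ve$, with $|\na^2\chi|\le C/\ve$. Then
\[
\mF=-\int_E\om\,(U\cdot\na\chi+\nu\Delta\chi)\,dx.
\]
The viscous term is $O(\nu\ve^{-1/2})=o(\ve^2)$. The other term is an average of $\ve^2\oint\om\,d\Psi$ over circles with $Y=\log r\in[\frac12\sqrt\ve,\sqrt\ve]$. On such a circle,
\[
\psi=Y\big(2\sin\theta+\ga+O(\ve)\big),\qquad\p_\theta\psi=2Y\cos\theta+O(\ve).
\]
Outside two fixed short arcs around $\theta=-a$ and $\theta=\pi+a$, we have $|\Psi|\ge c\ve^{-3/2}$, and \eqref{env} makes the contribution exponentially small. On the rear arc $\Psi$ is increasing, and on the front arc it is decreasing. So we may use $\Psi$ as the integration variable, with the majorant $Ce^{-|\Psi|}$.

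Points where $\Psi$ is bounded are within an angle $O(\ve)$ of the centre of the arc. There $\om=F(\Psi)+o(1)$ on the rear arc by Lemma \ref{rear}, and $\om=o(1)$ on the front arc by Lemma \ref{layer}(i). The claim follows from \eqref{F}.
\end{proof}

\subsection{Decay of the vorticity in the wake}\label{S5}

\begin{lemma}\label{wake}
If $(\sigma,W,\ga)$ is admissible and $\mF=0$, then
\[
|\om|\le Cr^{-4/5}\quad\text{in }E,\qquad\int_{x_1\ge2X_1}\om^2dx\le C\ve^2.
\]
\end{lemma}

\begin{proof}
Let $N=\sup\{x_1^{3/4}|\om|:x\in A_R,\ x_1\ge X_1\}$, with $N=0$ if this set is empty. On this set $W=\sigma J\om$, so \eqref{set} gives $\sigma N\le C/\ve$. By \eqref{env}, for $x_1\ge X_1$,
\begin{equation}\label{source}
|\om W|\le C\sigma N^{7/4}x_1^{-21/16}H_8^{1/4}\le C\ve^{-1}N^{3/4}\,\frac{H_2}{x_1}.
\end{equation}

{\bf Bound of the head pressure.} Since $\mF=0$, \eqref{Q} defines $Q\in W^{2,3}_{\rm loc}(E)$, and
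\[
\mL Q=\nu\om W.
\]
The interior gradient estimate on discs of radius $\nu$ gives $\nu|\na\om(x)|\le C\sup_{|x'-x|\le\nu}|\om(x')|$ for $r\ge2$. Hence, for $r\ge2$, $|\na Q|$ obeys the bounds \eqref{env} up to a constant factor. In particular $\na Q$ decays exponentially in each half-plane $\{x_1\le X'\}$. We can thus normalize $Q$ to tend to zero at infinity in all of them.

Integrate along a vertical line $x_1\ge X_1$, on which $\p_2\psi\ge\frac12$, starting from the end where $\Psi$ has the same sign as at the given point. We find
\[
|Q|\le C\ve^2e^{-|\Psi|}\quad\text{for }x_1=X_1,\qquad|Q|\le C\ve^2x_1^{1/5}\quad\text{for }x_1\ge X_1.
\]
Let $\Lambda=C(1+\ve N^{3/4})$ with $C$ large. By \eqref{source}, $|\mL Q|\le\Lambda\ve^2H_2/(100x_1)$. By \eqref{Hm} we may compare $\pm Q$ with $\Lambda\ve^2H_2+\eta x_1$ in $\{x_1\ge X_1\}$. Letting $\eta\to0$ gives
\[
|Q|\le\Lambda\ve^2H_2\qquad\text{for }x_1\ge X_1.
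\]

{\bf Bound of the vorticity.} Let $\rho\ge2X_1$. Let $\chi(x_1)$ be a standard cut-off which equals $1$ on $[\rho,8\rho]$ and is supported in $[\rho/2,16\rho]$. The integrals of $H_2^2$ and $H_8^2$ over its support are at most $C\ve^2\rho^{9/10}$. Testing the equation of $Q$ with $Q\chi$, we get
\[
\nu\int|\na Q|^2\chi=\frac12\int Q^2(\nu\Delta\chi+U\cdot\na\chi)-\int Q\chi\,\mL Q\le C\Lambda^2\ve^6\rho^{-1/10}.
\]
On the other hand, \eqref{Q} gives $|\na Q|^2=\om^2|U|^2+\nu^2|\na\om|^2-\nu U\cdot\na\om^2$. Integrating the last term by parts and using $|\om|\le CH_8$, we obtain
\begin{equation}\label{L2}
\int_{\rho\le x_1\le8\rho}\om^2dx\le C\int|\na Q|^2\chi+C\nu\ve^2\rho^{-1/10}\le C\Lambda^2\ve^2\rho^{-1/10}.
\end{equation}
The energy estimate for $\mL\om=0$ reads
\[
\int_{2\rho\le x_1\le4\rho}|\na\om|^2dx\le\frac C{\nu\rho}\int_{\rho\le x_1\le8\rho}\om^2dx.
\]
Consequently
\[
\int_{2\rho}^{4\rho}\max_{x_2}\om^2\,dx_1\le2\int_{2\rho\le x_1\le4\rho}|\om||\na\om|\,dx\le C\Lambda^2\rho^{-3/5}.
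\]
As in \cite{GW}, we finish with the maximum principle. It shows that $\max_{x_2}|\om|$ is nonincreasing in $x_1$ for $x_1\ge X_1$. Thus $|\om|\le C\Lambda x_1^{-4/5}$ for $x_1\ge8X_1$, and this is trivial for $X_1\le x_1\le8X_1$. In particular $N\le C(1+\ve N^{3/4})$. Since $N$ is finite, $N\le C$ and $\Lambda\le C$.

This proves the pointwise bound where $x_1\ge X_1$ and $|x_2|\le Cx_1$. Elsewhere it follows from \eqref{env} and \eqref{psilow}. Summing \eqref{L2} over dyadic $\rho$ gives the integral bound.
\end{proof}

\subsection{End of the proof}\label{S6}

\subsubsection{The a priori estimate}

We claim that, for small $\ve$ and all $R\ge2$,
\begin{equation}\label{apriori}
(\sigma,W,\ga)\text{ admissible and }\mF=0\quad\Longrightarrow\quad W\in\mU.
\end{equation}
The first inequality of \eqref{set} was checked after \eqref{fix}. The second follows from Lemmas \ref{rear} and \ref{wake}. For the third, take any sequence of such triples with $\ve\to0$ and pass to the subsequence of Lemma \ref{rear}. Fix a large $L$ and split the integral in \eqref{BS} into three parts.

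\emph{The region $r\ge X_1$.} By \eqref{env}, $|\om|\le C(1+\Psi^2/r)^{-8}$ in $E$. Interpolation with Lemma \ref{wake} gives $|W|\le Cr^{-7/10}(1+\Psi^2/r)^{-1}$. On the annulus $r\simeq\rho$ we apply Lemma \ref{thin} with $Z=\Psi/\sqrt\rho$, $\ell\simeq\rho$ and $h\simeq\ve^2\sqrt\rho$. Summing over dyadic annuli gives
\begin{equation}\label{tail}
\sup_x\int_{|x'|\ge\rho}\frac{|W(x')|}{|x-x'|}\,dx'\le C\ve^{3/2}\rho^{-3/40},\qquad\rho\ge X_1.
\end{equation}

\emph{The region $r\le X_1$, $d\ge L\ve$.} Here $|W|\le Ce^{-|\Psi|}$. The part where $d\simeq\rho$ is covered by a bounded number of squares of side $\simeq\rho$, on each of which some partial derivative of $\psi$ has modulus at least $c\rho$. By Lemma \ref{thin} it contributes at most $C\ve^{3/2}\rho^{-1/2}$. The dyadic sum is at most $C\ve L^{-1/2}$.

\emph{The discs $|\zeta-\zeta_\pm|\le L\ve$.} By Lemma \ref{layer}(i), the front disc contributes $o(\ve)$. By Lemmas \ref{rear} and \ref{mono}(ii), the rear disc contributes at most $(K_0+o(1))\ve$.

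Letting $\ve\to0$ and then $L\to\infty$, we get $\limsup\ve^{-1}\|\na v\|_{L^\infty}\le K_0/\pi<K$. This proves \eqref{apriori}.

\subsubsection{Proof of Case I}

Fix $\ve$ small and $R\ge2$. On $\overline\mU\times[-\ga_0,\ga_0]$ consider
\[
\mathcal T_\sigma(W,\ga)=\big(W-\sigma J\tilde\om,\ \mF(W,\ga)\big),\qquad0\le\sigma\le1.
\]
By Lemma \ref{lin}, this is a homotopy of compact perturbations of the identity. At a zero of $\mathcal T_\sigma$ we have $W\in\mU$ by \eqref{apriori}, and $|\ga|<\ga_0$ by Lemma \ref{flux} and \eqref{sign}. So the Leray-Schauder degree does not depend on $\sigma$.

The triples $(0,0,\pm\ga_0)$ are admissible, so $\mF(0,-\ga_0)<0<\mF(0,\ga_0)$. The homotopy $(W,\mF(tW,\ga))$, $0\le t\le1$, has no zeros on the boundary. It joins $\mathcal T_0$ to a product map of degree $1$. Hence $\mathcal T_1$ has a zero. By Lemma \ref{rear}, $\tilde\om=\om$ at this zero. We have solved \eqref{sys} with $J\om$ replaced by $J\om\mathbf 1_{A_R}$.

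Now let $R\to\infty$ with $\ve$ fixed. All the bounds above are uniform in $R$. By local elliptic estimates, along a subsequence $\ga\to\ga_\nu$, $\psi$ converges in $C^1_{\rm loc}(\overline E)$, and $\om$ converges in $C_{\rm loc}(\overline E)\cap C^1_{\rm loc}(E)$. By \eqref{BS} and \eqref{tail},
\[
|\na v(x)|\le C\rho^{-3/40}+C\rho^2/|x|\qquad\text{for }|x|\ge2\rho\ge2X_1,
\]
uniformly in $R$. So the limit satisfies $U\to\boldsymbol e_1$ uniformly at infinity, and solves \eqref{sys}.

The limit $\om$ is locally H\"older continuous in $\overline E$. If $\om\in C^{j,\vartheta}$, then $\psi\in C^{j+2,\vartheta}$ and $b\,\p_r\psi\in C^{j+1,\vartheta}$, whence $\om\in C^{j+1,\vartheta}$. Thus the solution is smooth up to the boundary.

The bound $\|\na v\|_{L^\infty}\le K\ve$ gives the first part of \eqref{conv}, and Lemma \ref{flux} gives $\Phi(\ga_\nu)\to0$. By Lemma \ref{wake}, the integral of $\om^2$ over $\{x_1\ge2X_1\}$ is $O(\ve^2)$. On the complement, \eqref{env} and \eqref{psilow} give $|\om|\le Ce^{-cr}e^{-|\Psi|/2}$. Along any sequence $\ve\to0$ with $\ga_\nu$ convergent, $|\Psi|\to\infty$ almost everywhere. Hence $\|\om\|_{L^2}\to0$, and \eqref{conv} is proved.

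Finally, let $\tilde v$ be $v$ times a smooth cut-off which vanishes near $\p E$ and equals $1$ for $r\ge2$. Then $\Delta\tilde v\in L^2(\R^2)$ and $\na\tilde v$ is bounded. The difference between $\p_i\p_j\tilde v$ and the corresponding double Riesz transform of $\Delta\tilde v$ is harmonic, and its averages over large discs tend to zero. So it vanishes, and $\na^2\psi\in L^2(E)$. Since $f''=O(r^{-3})$, we conclude that $\na u\in L^2(\mD)$. \qed

\subsubsection{Proof of Case II}

Here $f(\bar\zeta)=\overline{f(\zeta)}$, so $b$ and $J$ are even in $x_2$. Take $\ga=0$. Then $F$ is odd and $\Phi(0)=0$. If $W$ is odd in $x_2$, so are $\psi$, $\om$ and $\tilde\om$, and therefore $\mF=0$. By \eqref{apriori}, the map $W\mapsto W-\sigma J\tilde\om$ has no odd zeros on $\p\mU$. In the space of odd functions its degree is $1$ for $\sigma=0$, and hence for $\sigma=1$. The rest of the proof is the same as in Case I. \qed

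\section{Proof of Theorem \ref{th2}}

We return to the physical domain, and write $\om=\p_2u_1-\p_1u_2$. We use the following result of Sazonov \cite{Saz}; see also \cite[Sections XII.7--XII.8]{Galdi}.

\begin{lemma}\label{far}
Let $(u,p)$ be a smooth solution of the steady Navier-Stokes equations outside a disc, with finite Dirichlet integral, zero flux through large circles, and $u\to\boldsymbol e_1$ uniformly at infinity. Then there is a constant $p_\infty$ such that $u-\boldsymbol e_1$ and $p-p_\infty$ belong to $L^q$ near infinity for every $q>3$.
\end{lemma}

Test \eqref{NS} with $(u-\boldsymbol e_1)\chi(x/\rho)$, where $\chi$ is a standard cut-off. The terms containing $\na\chi$ are bounded by
\[
\frac C\rho\int_{\rho\le|x|\le2\rho}|u-\boldsymbol e_1|\,\big(|u-\boldsymbol e_1|+|p-p_\infty|+|\na u|\big)\,dx.
\]
This tends to zero as $\rho\to\infty$, by Lemma \ref{far} with $q=7/2$ and because $\na u\in L^2$. Using \eqref{NSB} in the boundary term, we arrive at
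\[
f_1=2\nu\int_\mD|\bS u|^2dx+\nu\alpha\int_{\p\mD}|u|^2dS.
\]
Next, $2|\bS u|^2=\om^2+2\na\cdot(u\cdot\na u)$, and $(u\cdot\na u)\cdot\boldsymbol n=\kappa|u|^2$ on $\p\mD$ by the Appendix. Integrate this identity against the same cut-off, writing $u\cdot\na u=(u-\boldsymbol e_1)\cdot\na u+\p_1u$ in the error term. The first part tends to zero as above. The second is zero because $\na\cdot u=0$. Therefore
\[
\frac{f_1}\nu=\int_\mD\om^2dx+\int_{\p\mD}(\alpha+2\kappa)|u|^2dS,
\]
and the drag formula follows from \eqref{conv}. For the unit disc, $|u^0|=2|\sin\theta|$ on the boundary, which gives the stated value.

For the lift, fix a smooth, compactly supported, divergence-free field $\varphi$ which equals $\boldsymbol e_2$ near $\overline{\mathcal O}$. Testing \eqref{NS} with $\varphi$ and using \eqref{conv},
\[
f_2=\int_\mD(u\otimes u:\na\varphi+\nu u\cdot\Delta\varphi)\,dx=\int_\mD u^{\ga_\nu}\otimes u^{\ga_\nu}:\na\varphi\,dx+O(\nu^{1/4}).
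\]
The last integral is the lift of the ideal flow $u^{\ga_\nu}$. It equals $2\pi\ga_\nu$ by the Kutta-Joukowski theorem. \qed

\section*{Appendix. The boundary condition in terms of the vorticity}

Let $\boldsymbol N=-\boldsymbol n$ and $\boldsymbol t=(N_2,-N_1)$. For $u=\na^\perp\psi$ in $\mD$ we have $u\cdot\boldsymbol t=\p_N\psi$ and
\[
\om=\Delta\psi=\p_Nu\cdot\boldsymbol t-\p_tu\cdot\boldsymbol N.
\]
Differentiate $u\cdot\boldsymbol N=0$ along the boundary. Since $\p_t\boldsymbol N=\kappa\boldsymbol t$, we find $\p_tu\cdot\boldsymbol N=-\kappa\,u\cdot\boldsymbol t$. Hence $(u\cdot\na u)\cdot\boldsymbol n=\kappa|u|^2$, and
\[
2(\bS u\cdot\boldsymbol N)\cdot\boldsymbol t=\om-2\kappa\,u\cdot\boldsymbol t.
\]
So \eqref{NSB} means that $\psi$ is constant on $\p\mD$ and $\om=(\alpha+2\kappa)\p_N\psi$ there. Under the conformal map $\p_N$ becomes $|f'|^{-1}\p_r$, which gives the boundary condition in \eqref{sys}.

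\end{document}
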